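\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\title[The two-point inequality in Banach spaces]
{Weissler's two-point inequality in every Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B35, 46B20, 46L52, 47A30, 60E15}
\keywords{Complex hypercontractivity, Hamming cube, two-point inequality,
Schatten classes, spin systems, wave equation}

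\begin{document}

\begin{abstract}
For every complex Banach space $E$ and all $1\le p,q<\infty$, we find the
complex numbers $z$ for which the noise operator $T_z$ is a contraction from
$L^p(E)$ to $L^q(E)$ on Hamming cubes of all dimensions. For $p\le q$ the
answer is Weissler's region intersected with one lens, which depends on $E$
but not on the exponents. We compute this lens for Lebesgue spaces and
Schatten classes. We then extend Weissler's characterization to fermions and
other spin systems when $p\le q$ lie on the same side of $2$. The proof rests
on d'Alembert's formula and does not use the scalar theorem.
\end{abstract}

\maketitle

\section{Statements and idea of the proof}

The sharp hypercontractive inequalities with a real parameter are due to
Bonami, Nelson, and Gross \cite{Bonami,Nelson,Gross}. Complex parameters
entered with Beckner's work on the Hausdorff--Young inequality
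\cite{Beckner}. Weissler \cite{Weissler} proposed a description of all
admissible parameters on the Hamming cube, and proved it outside the ranges
$2<p\le q<3$ and $3/2<p\le q<2$. In those ranges, Ivanisvili--Nazarov
\cite{IN} settled $p=q$ and Huang--Ivanisvili \cite{HI} settled $p<q$.
Wu \cite{Wu1,Wu2} then gave another proof and treated $p>q$ on the two-point
space. For $p>q$ the inequality need not tensorize, and his papers make no
claim about higher dimensions. For the Gaussian theory see
\cite{Janson,IK}. All these results concern scalar functions. Here we solve
the problem for functions with values in an arbitrary Banach space.

Let $E\ne\{0\}$ be a complex Banach space. For $f:\{-1,1\}^n\to E$ put
\[
 T_zf(x)=\sum_{S\subseteq[n]}z^{|S|}\widehat f(S)\prod_{j\in S}x_j,
 \qquad \|f\|_p=\bigl(\E\|f(x)\|^p\bigr)^{1/p},
\]
where $x$ is uniformly distributed. Let $\mathcal C_{p,q}(E)$ be the set of
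$z\in\C$ such that $\|T_zf\|_q\le\|f\|_p$ for all $n$ and all $f$. For $n=1$
this is the two-point inequality
\begin{equation}\label{eq:two}
 \left(\frac{\|a+zb\|^q+\|a-zb\|^q}{2}\right)^{1/q}
 \le\left(\frac{\|a+b\|^p+\|a-b\|^p}{2}\right)^{1/p},
 \qquad a,b\in E.
\end{equation}
Define Weissler's region and a family of lenses by
\begin{align*}
 \Om_{p,q}&:=\{z\in\C:|p-2-z^2(q-2)|\le p-q|z|^2\},\\
 \La_k&:=\{z\in\C:k|1-z^2|\le1-|z|^2\},\qquad 0\le k\le1.
\end{align*}
As $k$ increases, the lenses shrink strictly from the closed unit disc to
$[-1,1]$. Note that $\Om_{s,s}=\La_{|1-2/s|}$. The scalar theorem states that
$\mathcal C_{p,q}(\C)=\Om_{p,q}$ for $p\le q$.

We attach one number to $E$. Let $\theta(E)$ be the largest
$\theta\in[0,1]$ such that
\[
 \|a+i\theta b\|^2+\|a-i\theta b\|^2\le\|a+b\|^2+\|a-b\|^2
 \qquad\text{for all }a,b\in E,
\]
and put
\[
 k(E):=\frac{1-\theta(E)^2}{1+\theta(E)^2}.
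\]

\begin{theorem}\label{thm:main}
Let $E\ne\{0\}$ be a complex Banach space and let $1\le p,q<\infty$.
\begin{enumerate}
\item[(a)] If $p\le q$, then
$\mathcal C_{p,q}(E)=\Om_{p,q}\cap\La_{k(E)}$. This is also the set of $z$
for which \eqref{eq:two} holds.
\item[(b)] If $p>q$, then $\mathcal C_{p,q}(E)=\Om_{s,s}\cap\La_{k(E)}$,
where $s$ is the point of $[q,p]$ closest to $2$.
\end{enumerate}
\end{theorem}

No smoothness of the norm is assumed. Since $k(\C)=0$, part (a) contains the
main theorem of \cite{HI}, and indeed all of Weissler's conjecture. Part (b)
may be compared with Wu's result that the scalar inequality \eqref{eq:two}
holds exactly on $\Om_{p,q}\cap\La_0$, whatever the order of $p$ and $q$.

The number $k(E)$ can be computed for the classical spaces. Write $S_r$ for
the Schatten class, with norm $(\tr|A|^r)^{1/r}$.

\begin{theorem}\label{thm:schatten}
Let $1\le r<\infty$, and let $E$ be a space $L^r(\mu)$ or $S_r$ of dimension
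at least two. Then $k(E)=|1-2/r|$. Thus, for $1\le p\le q<\infty$,
\[
 \mathcal C_{p,q}(E)=\Om_{p,q}\cap\Om_{r,r},
\]
and this is all of $\Om_{p,q}$ when $p\le r\le q$.
\end{theorem}

For $L^r(\mu)$ with $p\le r\le q$, the last assertion follows from the scalar
theorem by Minkowski's inequality. That reduction is unavailable for other
$r$, and for matrices. The closest earlier result is due to Qiu--Xiong
\cite{QX}. In proving a sharp noncommutative Hausdorff--Young inequality,
they obtained the infinitesimal form of \eqref{eq:two} in noncommutative
$L^r$ at $z=i/\sqrt{r-1}$, $r>2$. Contractivity of general symmetric
semigroups in a sector is studied by Kriegler \cite{Kriegler} on
noncommutative spaces and by He \cite{He} on mixed-norm spaces.

The variables may also be made noncommutative. A \emph{spin system} is the
universal $*$-algebra $\mathcal A$ generated by self-adjoint unitaries
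$x_1,\dots,x_n$, each pair of which is prescribed either to commute or to
anticommute. The ordered monomials $x_S$ form a basis. Put
$\tau(1)=1$, $\tau(x_S)=0$ for $S\ne\varnothing$, and
\[
 \|X\|_p=(\tau|X|^p)^{1/p},\qquad T_zx_S=z^{|S|}x_S.
\]
If all pairs commute we recover the cube, and if all pairs anticommute we
get the fermion algebra. Real hypercontractivity was proved by Carlen--Lieb
\cite{CL} for fermions and by Biane \cite{Biane} in general.

\begin{theorem}\label{thm:spin}
Let $\mathcal A$ be a spin system with $n\ge1$ generators, and let
$2\le p\le q<\infty$ or $1<p\le q\le2$. Then $\|T_zX\|_q\le\|X\|_p$ for all
$X\in\mathcal A$ if and only if $z\in\Om_{p,q}$.
\end{theorem}

This covers all the exponents treated in \cite{HI}. We have not been able to
prove or disprove Theorem~\ref{thm:spin} for $p<2<q$.
Theorems~\ref{thm:main} and~\ref{thm:schatten} have no such restriction.

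\subsection*{A guide to the argument}

\emph{Four points on a parallelogram.}
The points $a\pm b$ and $a\pm zb$ are the vertices of the parallelogram
\[
 \{a+tb+yzb:\ |t|+|y|\le1\}.
\]
Put $V(t,y)=\|a+tb+yzb\|^p$, and suppose for now that the norm is smooth.
When $p=q$, inequality \eqref{eq:two} says that the alternating sum of $V$
over the vertices is nonnegative. By d'Alembert's formula, this sum is half
the integral of $V_{tt}-V_{yy}$. But $V_{tt}\ge V_{yy}$ is just
\eqref{eq:two} for infinitesimal $b$. So in the diagonal case the global
inequality is an integral of the local one.

\emph{A weight that changes the exponent.}
For $m=q/p>1$ the local condition becomes
\[
 V_{tt}-V_{yy}\ge(m-1)V_y^2/V.
\]
Let $v(y)$ agree with $V(0,y)$ at $y=\pm1$, and let $v^m$ be affine. Then
$W=v^{m-1}(V-v)$ satisfies
\[
 W_{tt}-W_{yy}\ge(m-1)\frac{v^{m-1}}V\Bigl(V_y-\frac{v'}vV\Bigr)^2\ge0,
\]
and d'Alembert's formula for $W$ gives \eqref{eq:two}. The weight plays the
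role of the dual martingale in Neveu's proof of Nelson's theorem
\cite{Neveu}. Powers are not essential here. Proposition~\ref{prop:suff}
also proves, for $C^3$ functions $P$ and $Q$, the two-point counterpart of
the Gaussian $(P,Q)$ inequality of Ivanisvili--Kalantzopoulos, which was
formulated in \cite{IK}.

\emph{Why one number describes the space.}
At a point $u\ne0$, split an increment as $\lambda u+c$, with $c$ in the
complex tangent space of the sphere. The Hessian of $\|\cdot\|^p$ splits
accordingly. The part in $\lambda$ is the same as for scalars, and it
produces $\Om_{p,q}$. The part in $c$ does not involve $p$, and it produces a
lens. Nonsmooth norms are handled by approximation in one direction and by
Aleksandrov's theorem in the other.

\emph{The remaining statements.}
For $p>q$, sums of random translates reduce the problem to a diagonal case.
For Schatten classes, the Hessian is a sum of scalar Hessians with exponents
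between $2$ and $r$. For spin systems, we factor $T_z$ into an $L^p$
contraction, supplied by Theorem~\ref{thm:schatten}, and a flow along which
the exponent increases.

\section{The proof, step by step}

\subsection{Step 1: quadratic forms and lenses}

Every real quadratic form on $\C$ can be written as
$B(w)=\alpha|w|^2+\Rea(\beta w^2)$, and $B\ge0$ if and only if
$|\beta|\le\alpha$. Put
\[
 D_s(w):=(s-1)(\Rea w)^2+(\Ima w)^2=\frac s2|w|^2+\frac{s-2}2\Rea(w^2).
\]
Applying the positivity criterion to differences of forms, we obtain
\begin{align}
 D_q(zw)\le D_p(w)\ \text{ for all }w
 &\iff z\in\Om_{p,q},\label{eq:local}\\
 B(zw)\le B(w)\ \text{ for all }w
 &\iff |\beta|\,|1-z^2|\le\alpha(1-|z|^2).\label{eq:lens}
\end{align}
Since $D_s$ increases with $s$, \eqref{eq:local} shows that
$\Om_{p,q}\subseteq\Om_{r,r}$ whenever $p\le r\le q$.

\subsection{Step 2: the wave inequality}

Let $\Diamond=\{(t,y):|t|+|y|\le1\}$. For $W\in C^2(\Diamond)$,
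d'Alembert's formula reads
\begin{equation}\label{eq:dal}
 W(1,0)+W(-1,0)-W(0,1)-W(0,-1)
 =\frac12\iint_\Diamond(W_{tt}-W_{yy})\,dt\,dy.
\end{equation}
To check it, substitute $t=\xi+\eta-1$ and $y=\xi-\eta$ with
$\xi,\eta\in[0,1]$. Then $W_{tt}-W_{yy}=\partial_\xi\partial_\eta W$ and
$dt\,dy=2\,d\xi\,d\eta$.

Let $I$ be an open interval. Call $F\in C^3(I)$ \emph{admissible} if $F'>0$
and either $F$ is affine, or $F''>0$ and $F'/F''$ is concave. The powers
$F(v)=v^m$, $m\ge1$, are admissible on $(0,\infty)$.

\begin{lemma}[Wave inequality]\label{lem:wave}
Let $F$ be admissible on $I$, and let $V\in C^2(\Diamond;I)$ satisfy
\begin{equation}\label{eq:wave}
 V_{tt}-V_{yy}\ge\frac{F''(V)}{F'(V)}\,V_y^2.
\end{equation}
Then
\[
 F^{-1}\left(\frac{F(V(0,1))+F(V(0,-1))}2\right)\le\frac{V(1,0)+V(-1,0)}2.
\]
\end{lemma}

\begin{proof}
For affine $F$, apply \eqref{eq:dal} to $V$. Otherwise put $h=F'/F''$, and
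define $v:[-1,1]\to I$ by
\[
 F(v(y))=\frac{1+y}2F(V(0,1))+\frac{1-y}2F(V(0,-1)).
\]
Set $g=F'(v)>0$ and $\gamma=v'/h(v)$. The product $gv'$ is constant, and
$g'=gv'/h(v)$. Hence
\[
 g'=g\gamma,\qquad g''=-g\gamma^2h'(v),\qquad
 -gv''=g'v'=g\gamma^2h(v).
\]
For $W(t,y)=g(y)\bigl(V(t,y)-v(y)\bigr)$ this gives
\begin{align*}
 W_{tt}-W_{yy}
 &=g\Bigl[V_{tt}-V_{yy}-2\gamma V_y
    +\gamma^2\bigl(h(v)+h'(v)(V-v)\bigr)\Bigr]\\
 &\ge g\Bigl[\frac{V_y^2}{h(V)}-2\gamma V_y+\gamma^2h(V)\Bigr]\ge0,
\end{align*}
where we used \eqref{eq:wave} and the concavity of $h$. Since
$W(0,\pm1)=0$, formula \eqref{eq:dal} yields
$V(1,0)+V(-1,0)\ge2v(0)$, as claimed.
\end{proof}

\subsection{Step 3: the Hessian of a complex norm}

Let $N$ be a complex norm on $\C^2$. Call $u\ne0$ \emph{regular} if $N$ has
a second-order Taylor expansion at $u$. With $\rho=N(u)$, write it as
\begin{equation}\label{eq:taylor}
 N(u+b)=\rho\bigl(1+\Rea\ell_u(b)+\tfrac12H_u(b)+o(|b|^2)\bigr).
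\end{equation}
Here $\ell_u$ is complex linear, and $H_u$ is a real quadratic form, which
is nonnegative by convexity. From $N(u+wu)=|1+w|\rho$ we get $\ell_u(u)=1$.
Thus every $b\in\C^2$ decomposes as
\begin{equation}\label{eq:split}
 b=\lambda u+c,\qquad \lambda\in\C,\quad c\in\ker\ell_u.
\end{equation}

\begin{lemma}[Splitting of the Hessian]\label{lem:hess}
Let $P\in C^2(0,\infty)$ with $P'>0$, and put
$p(\rho)=1+\rho P''(\rho)/P'(\rho)$. If $u$ is regular and $b$ is as in
\eqref{eq:split}, then, for real $t\to0$,
\[
 P(N(u+tb))=P(\rho)+\rho P'(\rho)
 \Bigl[t\Rea\lambda+\frac{t^2}2\bigl(D_{p(\rho)}(\lambda)+H_u(c)\bigr)\Bigr]
 +o(t^2).
\]
\end{lemma}

\begin{proof}
The vector $tc/(1+t\lambda)$ lies in $\ker\ell_u$. By homogeneity and
\eqref{eq:taylor},
\begin{align*}
 N(u+tb)&=|1+t\lambda|\,N\Bigl(u+\frac{tc}{1+t\lambda}\Bigr)\\
 &=\rho\Bigl[1+t\Rea\lambda
   +\frac{t^2}2\bigl((\Ima\lambda)^2+H_u(c)\bigr)\Bigr]+o(t^2).
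\end{align*}
Now expand $P$ at $\rho$.
\end{proof}

Let $Z(E)$ be the set of $z$ for which \eqref{eq:two} holds with $p=q=2$.
Taking $a=0$ shows that it lies in the closed unit disc. We write $Z(N)$
when $E=(\C^2,N)$.

\begin{lemma}[Smoothing]\label{lem:smooth}
Every complex norm $N$ on $\C^2$ is a pointwise limit of complex norms
$N_\delta$ that are smooth off the origin and satisfy
$Z(N)\subseteq Z(N_\delta)$.
\end{lemma}

\begin{proof}
Let $G$ be a $2\times2$ matrix of independent standard complex Gaussians,
and put $N_\delta(u)^2=\E N(u+\delta Gu)^2$. This is a norm, and it tends to
$N$ as $\delta\to0$. For the inclusion, apply \eqref{eq:two} with $p=q=2$ to
$a+\delta Ga$ and $b+\delta Gb$, and take expectations. Smoothness for
$u\ne0$ follows from
\[
 N_\delta(u)^2=\frac1{(\pi\delta^2|u|^2)^2}
 \int_{\C^2}N(v)^2\exp\Bigl(-\frac{|v-u|^2}{\delta^2|u|^2}\Bigr)\,dv,
\]
where $|\cdot|$ is the Euclidean norm.
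\end{proof}

\subsection{Step 4: sufficiency}

Let $P,Q\in C[0,\infty)\cap C^3(0,\infty)$ have positive derivatives, and
suppose that $F=Q\circ P^{-1}$ is admissible on $P((0,\infty))$. Put
\[
 p(\rho)=1+\frac{\rho P''(\rho)}{P'(\rho)},\qquad
 q(\rho)=1+\frac{\rho Q''(\rho)}{Q'(\rho)}.
\]

\begin{proposition}[Local implies global]\label{prop:suff}
We have $Z(E)=\La_{k(E)}$. If $z\in\La_{k(E)}$ and
$z\in\Om_{p(\rho),q(\rho)}$ for every $\rho>0$, then for all $a,b\in E$,
\begin{equation}\label{eq:PQ}
 Q^{-1}\Bigl(\frac{Q(\|a+zb\|)+Q(\|a-zb\|)}2\Bigr)
 \le P^{-1}\Bigl(\frac{P(\|a+b\|)+P(\|a-b\|)}2\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Fix $z_0\in Z(E)\setminus\{\pm1\}$, and put
$k_0=(1-|z_0|^2)/|1-z_0^2|\in[0,1]$. We first prove \eqref{eq:PQ} with the
hypothesis $z\in\La_{k(E)}$ replaced by $z\in\La_{k_0}$.

We may assume that $a,b$ is a basis of a space $(\C^2,N)$ with
$z_0\in Z(N)$. For independent $a,b$, take their span. A dependent pair can
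be placed isometrically in Euclidean $\C^2$, where $Z$ is the whole disc,
and approximated by independent pairs. By Lemma~\ref{lem:smooth}, we may
also assume that $N$ is smooth off the origin.

Let $u\ne0$ and $c\in\ker\ell_u$. Use the condition $z_0\in Z(N)$ on the
pair $(u,twc)$ and let $t\to0$. This shows that the form
$B(w)=H_u(wc)=\alpha|w|^2+\Rea(\beta w^2)$ satisfies $B(z_0w)\le B(w)$.
By \eqref{eq:lens}, $|\beta|\le k_0\alpha$. Since $\alpha\ge0$ and
$z\in\La_{k_0}$, a second use of \eqref{eq:lens} gives
\begin{equation}\label{eq:tangent}
 H_u(zc)\le H_u(c).
\end{equation}

Put $V(t,y)=P(N(u))$, where $u=a+tb+yzb\ne0$, and split $b$ at $u$ as in
\eqref{eq:split}. Then $zb=z\lambda u+zc$, and Lemma~\ref{lem:hess} gives
$V_y=\rho P'(\rho)\Rea(z\lambda)$. The same lemma, with \eqref{eq:tangent}
and \eqref{eq:local}, gives
\begin{align*}
 V_{tt}-V_{yy}
 &\ge\rho P'(\rho)\bigl[D_{p(\rho)}(\lambda)-D_{p(\rho)}(z\lambda)\bigr]\\
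 &\ge\rho P'(\rho)\bigl[D_{q(\rho)}(z\lambda)-D_{p(\rho)}(z\lambda)\bigr]\\
 &=\rho P'(\rho)\bigl(q(\rho)-p(\rho)\bigr)\bigl(\Rea(z\lambda)\bigr)^2.
\end{align*}
By the chain rule, $q(\rho)-p(\rho)=\rho P'(\rho)F''(V)/F'(V)$. So $V$
satisfies \eqref{eq:wave}, and Lemma~\ref{lem:wave} proves \eqref{eq:PQ}.

The choice $z_0=i\theta(E)$ has $k_0=k(E)$, which proves the second
assertion. Next take $P(\rho)=Q(\rho)=\rho^2$. We find that
$\La_{k_0}\subseteq Z(E)$ for every choice of $z_0$. In particular
$\La_{k(E)}\subseteq Z(E)$. Conversely, $\La_{k_0}$ contains
$i\sqrt{(1-k_0)/(1+k_0)}$, so the definition of $\theta(E)$ gives
$k(E)\le k_0$. Hence $z_0\in\La_{k_0}\subseteq\La_{k(E)}$. The points $\pm1$
belong to every lens.
\end{proof}

Now let $1\le p\le q<\infty$ and $z\in\Om_{p,q}\cap\La_{k(E)}$. Taking
$P(\rho)=\rho^p$ and $Q(\rho)=\rho^q$ proves \eqref{eq:two}. The usual
induction passes to the cube. Write $f=A(x')+x_nB(x')$, and let $T_z'$ act
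in $x'=(x_1,\dots,x_{n-1})$. By \eqref{eq:two}, Minkowski's inequality, and
the induction hypothesis,
\[
 \|T_zf\|_q
 \le\bigl\|\,\|T'_zf\|_{L^p(x_n;E)}\bigr\|_{L^q(x')}
 \le\bigl\|\,\|T'_zf\|_{L^q(x';E)}\bigr\|_{L^p(x_n)}
 \le\|f\|_p.
\]

\subsection{Step 5: necessity}

The next proposition completes the proof of Theorem~\ref{thm:main}(a). It
allows either order of the exponents.

\begin{proposition}\label{prop:nec}
Let $1\le p,q<\infty$. If \eqref{eq:two} holds in $E$, then
$z\in\Om_{p,q}\cap\La_{k(E)}$.
\end{proposition}

\begin{proof}
Taking $a=0$ gives $|z|\le1$. Taking $b=twa$ with $t\to0$ gives
$D_q(zw)\le D_p(w)$, so $z\in\Om_{p,q}$. It remains to show that
$z\in Z(E)$. This is clear if $\dim E=1$. Otherwise it suffices to consider
$E=(\C^2,N)$.

The function $U=N^2$ is convex on $\R^4$. Thus, for fixed $b$, the
distribution
\[
 \nu=\partial_b^2U-\partial_{zb}^2U
\]
is a locally finite signed measure. We show that $\nu\ge0$.

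We use Aleksandrov's theorem in the following form
\cite[Sections 6.3--6.4]{EG}: at almost every point, a convex function has a
second-order Taylor expansion whose Hessian is the density of the absolutely
continuous part of its distributional Hessian. Let $u\ne0$ be such a point
for $U$. It is regular for $N$. For $c\in\ker\ell_u$, inequality
\eqref{eq:two} for the pair $(u,tc)$ and \eqref{eq:taylor} give
$H_u(zc)\le H_u(c)$. By Lemma~\ref{lem:hess}, the density of $\nu$ at $u$ is
\[
 2\rho^2\bigl[(1-|z|^2)|\lambda|^2+H_u(c)-H_u(zc)\bigr]\ge0,
 \qquad b=\lambda u+c.
\]

For the singular part, let $x$ be a random sign. If $m\ge|d|$ are real and
$s\ge1$, then
\[
 m^2\le\|m+dx\|_s^2\le m^2+\max(s-1,1)\,d^2.
\]
For $s>2$ the upper bound is Bonami's inequality, which is also a case of
Step~4. Hence $\|m+dx\|_s^2$ and $\|m+dx\|_2^2$ differ by at most $sd^2$.
Apply this with $m\pm d=N(u\pm tb)$ and with $m\pm d=N(u\pm tzb)$. In both
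cases $|d|\le|t|N(b)$. So \eqref{eq:two} implies, for every $u$,
\[
 U(u+tb)+U(u-tb)-U(u+tzb)-U(u-tzb)\ge-2(p+q)t^2N(b)^2.
\]
Divide by $t^2$ and let $t\to0$ in the sense of distributions. We get
$\nu\ge-2(p+q)N(b)^2\,du$, so the singular part of $\nu$ is nonnegative too.

Finally, let $\phi\ge0$ be a smooth mollifier and put
$W(t,y)=(U*\phi)(a+tb+yzb)$. Since $\nu*\phi\ge0$, we have
$W_{tt}\ge W_{yy}$. Apply \eqref{eq:dal} and let $\phi$ tend to the point
mass at zero. The result is \eqref{eq:two} with both exponents equal to $2$.
\end{proof}

\subsection{Step 6: reversed exponents}

We prove Theorem~\ref{thm:main}(b). If $z\in\Om_{s,s}\cap\La_{k(E)}$, then
part (a) gives
\[
 \|T_zf\|_q\le\|T_zf\|_s\le\|f\|_s\le\|f\|_p.
\]
Conversely, let $z\in\mathcal C_{p,q}(E)\subseteq\mathcal C_{p,q}(\C)$.
Proposition~\ref{prop:nec} gives $z\in\La_{k(E)}$. It remains to prove
$z\in\Om_{s,s}$, and for this we use only scalar functions. If $s=2$, the
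condition is just $|z|\le1$.

Suppose $q<p<2$, so that $s=p$. We use Stein's method of random translates
\cite{Stein}. Assume $z\notin\Om_{p,p}$. By part (a), some
$f:\{-1,1\}\to\C$ has $\|f\|_p=1$ and $\|T_zf\|_p=M>1$. Let
$g=f^{\otimes n}$. The function $|T_zg|$ takes at most $n+1$ values. So some
value $\lambda$, taken with probability $\delta$, satisfies
\begin{equation}\label{eq:level}
 \delta\lambda^p\ge\frac{M^{np}}{n+1}.
\end{equation}
Put $K=\lceil1/\delta\rceil\le2/\delta$ and
\[
 G(x)=\sum_{j=1}^K\xi_j\,g(xy^{(j)}).
\]
Here the signs $\xi_j$ and the points $y^{(j)}\in\{-1,1\}^n$ are independent
and uniform, and the product $xy^{(j)}$ is coordinatewise. Since $p\le2$,
any complex numbers $c_j$ satisfy
\[
 \E\Bigl|\sum_j\xi_jc_j\Bigr|^p\le\sum_j|c_j|^p,\qquad
 \E\Bigl|\sum_j\xi_jc_j\Bigr|\ge\max_j|c_j|.
\]
As $T_z$ commutes with translations, it follows that
\[
 \frac\lambda2\le\lambda\bigl(1-(1-\delta)^K\bigr)
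 \le\E\|T_zG\|_1\le\E\|T_zG\|_q\le\E\|G\|_p\le K^{1/p}.
\]
Thus $\delta\lambda^p\le2^{p+1}$, which contradicts \eqref{eq:level} for
large $n$.

If $2<q<p$, then $s=q$. Taking adjoints gives
$\bar z\in\mathcal C_{q',p'}(\C)$, where the conjugate exponents satisfy
$p'<q'<2$. By the previous case $\bar z\in\Om_{q',q'}=\Om_{q,q}$, and this
set is invariant under conjugation. Theorem~\ref{thm:main} is proved.

\subsection{Step 7: Lebesgue spaces and Schatten classes}

To prove Theorem~\ref{thm:schatten} we must show that $Z(E)=\Om_{r,r}$.
The space $E$ contains the two-dimensional space $\ell_r^2$ isometrically.
For $a=(\alpha,\alpha)$ and $b=(\beta,-\beta)$ in $\ell_r^2$, the inequality
defining $Z(E)$ becomes the scalar inequality \eqref{eq:two} with $p=q=r$.
Hence $Z(E)\subseteq\Om_{r,r}$.

For the converse, fix $z\in\Om_{r,r}$. By Proposition~\ref{prop:nec}, it
suffices to prove \eqref{eq:two} in $E$ with $p=q=r$. For $L^r(\mu)$,
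integrate the scalar inequality. For $S_r$ it is enough, by density, to
consider square matrices of finite size. Fix $\delta>0$ and put
\[
 \varphi(u)=(u^2+\delta)^{r/2},\qquad
 \Phi(A)=\tr\varphi(|A|)
 =\frac12\tr\varphi\begin{pmatrix}0&A\\A^*&0\end{pmatrix}.
\]
The function $\Phi$ is smooth. The computation in the next lemma is
essentially that of \cite[Section 3]{QX}, where $z$ is purely imaginary.

\begin{lemma}[Matrix Hessian]\label{lem:matrix}
For all $A$ and $B$ we have $\partial_{zB}^2\Phi(A)\le\partial_B^2\Phi(A)$.
\end{lemma}

\begin{proof}
By unitary invariance and continuity, we may take $A$ diagonal with distinct
positive entries $u_j$. The block matrix above has eigenvalues $\pm u_j$ and
eigenvectors $(e_j,\pm e_j)/\sqrt2$. We use the standard formula
\[
 \partial_Y^2\tr\varphi(X)
 =\sum_{j,l}\frac{\varphi'(\lambda_j)-\varphi'(\lambda_l)}
 {\lambda_j-\lambda_l}\,|Y_{jl}|^2
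\]
for Hermitian $X$ and $Y$, written in an eigenbasis of $X$. A quotient with
$\lambda_j=\lambda_l$ is read as $\varphi''(\lambda_j)$. It gives
\[
 \partial_B^2\Phi(A)=\sum_{j,l}\left(
 \alpha_{jl}\Bigl|\frac{B_{jl}+\overline{B_{lj}}}2\Bigr|^2
 +\beta_{jl}\Bigl|\frac{B_{jl}-\overline{B_{lj}}}2\Bigr|^2\right),
\]
where
\[
 \alpha_{jl}=\frac{\varphi'(u_j)-\varphi'(u_l)}{u_j-u_l},\qquad
 \beta_{jl}=\frac{\varphi'(u_j)+\varphi'(u_l)}{u_j+u_l}>0.
\]
Put $s_{jl}=1+\alpha_{jl}/\beta_{jl}$. Separating real and imaginary parts,
we obtain
\begin{equation}\label{eq:sum}
 \partial_B^2\Phi(A)=\sum_{j,l}\beta_{jl}\left[
 D_{s_{jl}}\Bigl(\frac{B_{jl}+B_{lj}}2\Bigr)
 +D_{s_{jl}}\Bigl(\frac{B_{jl}-B_{lj}}{2i}\Bigr)\right].
\end{equation}

We claim that $s_{jl}$ lies between $2$ and $r$. The quantity
\[
 \frac{u\varphi''(u)}{\varphi'(u)}=1+(r-2)\frac{u^2}{u^2+\delta}
\]
lies between $1$ and $r-1$, which settles $j=l$. For $j\ne l$, write
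$u_j/u_l=e^{2\eta}$. By the mean value theorem,
$\varphi'(u_j)/\varphi'(u_l)=e^{2\gamma\eta}$ with $\gamma$ between $1$ and
$r-1$. Then $\alpha_{jl}/\beta_{jl}=\tanh(\gamma\eta)/\tanh\eta$. This lies
between $1$ and $\gamma$, because $\tanh$ is increasing and concave on
$[0,\infty)$. The claim follows.

Thus $|1-2/s_{jl}|\le|1-2/r|$, so $z\in\Om_{s_{jl},s_{jl}}$. The arguments
of the forms in \eqref{eq:sum} are complex linear in $B$, and we may apply
\eqref{eq:local} to each term.
\end{proof}

Apply \eqref{eq:dal} to $W(t,y)=\Phi(A+tB+yzB)$ and let $\delta\to0$. We get
\begin{equation}\label{eq:matrixtwo}
 \tr|A+zB|^r+\tr|A-zB|^r\le\tr|A+B|^r+\tr|A-B|^r,\qquad z\in\Om_{r,r}.
\end{equation}
This proves Theorem~\ref{thm:schatten}.

\subsection{Step 8: spin systems}

We turn to Theorem~\ref{thm:spin}. Necessity follows by taking $X=a+bx_1$.
The scalar case of Theorem~\ref{thm:main} and duality give
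$\Om_{p,q}=\Om_{q',p'}$. So, by duality in $\mathcal A$, it suffices to
prove sufficiency for $2\le p\le q$.

Represent $\mathcal A$ by left multiplication on $L^2(\mathcal A,\tau)$.
Then $\tau$ is the normalized matrix trace. Let $\sigma_j$ be the
trace-preserving $*$-automorphism that changes the sign of $x_j$ and fixes
the other generators. The operator $L=\frac12\sum_j(I-\sigma_j)$ satisfies
$Lx_S=|S|x_S$ and
\begin{equation}\label{eq:dirichlet}
 \tau\bigl((LX)Y^*\bigr)
 =\frac14\sum_j\tau\bigl((X-\sigma_jX)(Y-\sigma_jY)^*\bigr).
\end{equation}
We use the following case of Biane's theorem \cite[Theorem 5]{Biane}:
\begin{equation}\label{eq:biane}
 \|T_\rho X\|_q\le\|X\|_2
 \qquad\text{for }q\ge2,\quad 0\le\rho\le(q-1)^{-1/2}.
\end{equation}
Put $\Ent(R)=\tau(R\log R)-\tau(R)\log\tau(R)$. Differentiating
\eqref{eq:biane} at $q=2$, with $\rho=(q-1)^{-1/2}$, gives the logarithmic
Sobolev inequality
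\begin{equation}\label{eq:lsi}
 \Ent(R^2)\le2\tau\bigl((LR)R\bigr),\qquad R\in\mathcal A,\quad R\ge0.
\end{equation}

First consider $p=q$. Write $X=A+B$ with $\sigma_jA=A$ and $\sigma_jB=-B$.
Then $\|A+wB\|_p=\|A-wB\|_p$ for every $w\in\C$. So \eqref{eq:matrixtwo}
gives $\|A+zB\|_p\le\|X\|_p$. Doing this for $j=1,\dots,n$ in turn, we obtain
\begin{equation}\label{eq:spindiag}
 \|T_zX\|_p\le\|X\|_p,\qquad z\in\Om_{p,p}.
\end{equation}

For $p<q$ we use a flow. The condition on the path is the one introduced in
\cite{HI}, but here the exponent must not decrease. The passage from scalars
to matrices adapts the method of Kriegler \cite{Kriegler}.

\begin{lemma}[Flow with increasing exponent]\label{lem:flow}
Let $s(t)>2$ and $\mu(t)\in\C\setminus\{0\}$ be $C^1$ functions on an
interval. Suppose that $\dot s\ge0$ and that $D_{s(t)}(\mu(t)w)$ is
nonincreasing in $t$ for every $w\in\C$. Then $\|T_{\mu(t)}X\|_{s(t)}$ is
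nonincreasing for every $X\in\mathcal A$.
\end{lemma}

\begin{proof}
Fix $t$, and put $\zeta=-\dot\mu/\mu$ and $J(Y)=Y|Y|^{s-2}$. For
$Y=T_\mu X\ne0$ we have $\dot Y=-\zeta LY$, and hence
\begin{equation}\label{eq:deriv}
 \|Y\|_s^s\,\frac d{dt}\log\|Y\|_s
 =\frac{\dot s}{s^2}\Ent(|Y|^s)-\Rea\bigl[\zeta\,\tau((LY)J(Y)^*)\bigr].
\end{equation}
Let $D_s(\cdot,\cdot)$ be the symmetric bilinear form of $D_s$. The
hypothesis says that $2D_s(w,\zeta w)\ge\dot s(\Rea w)^2$ for all $w$.

Given $y_1,y_2\in\C$, put $y=y_2+\xi(y_1-y_2)$ for $0\le\xi\le1$, and
$w=(y_1-y_2)|y|/y$ where $y\ne0$. Integrating the derivative of $J(y)$ along
this segment gives
\begin{align}
 \Rea\bigl[\zeta(y_1-y_2)\overline{(J(y_1)-J(y_2))}\bigr]
 &=\int_0^1|y|^{s-2}D_s(w,\zeta w)\,d\xi\notag\\
 &\ge\frac{2\dot s}{s^2}\int_0^1\bigl(\partial_\xi|y|^{s/2}\bigr)^2d\xi\notag\\
 &\ge\frac{2\dot s}{s^2}\bigl(|y_1|^{s/2}-|y_2|^{s/2}\bigr)^2.\notag
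\end{align}
The last step uses $\dot s\ge0$. Taking $y_1=\eta u$ and $y_2=v$, with
$u,v\ge0$ and $|\eta|=1$, we find
\begin{equation}\label{eq:scalar}
 \Rea\bigl[\zeta(u^s+v^s-\eta uv^{s-1}-\bar\eta vu^{s-1})\bigr]
 \ge\frac{2\dot s}{s^2}(u^{s/2}-v^{s/2})^2.
\end{equation}
The left side is real affine in $\eta$, so \eqref{eq:scalar} holds for all
$|\eta|\le1$.

Now let $Y_1=\sum_ju_je_jf_j^*$ and $Y_2=\sum_lv_lg_lh_l^*$ be singular value
decompositions, with four orthonormal bases. Put
\[
 \omega_{jl}=(g_l^*e_j)(f_j^*h_l),\qquad
 m_{jl}=\tfrac12\bigl(|g_l^*e_j|^2+|f_j^*h_l|^2\bigr).
\]
The matrix $(m_{jl})$ is doubly stochastic, and $|\omega_{jl}|\le m_{jl}$.
Whenever $m_{jl}>0$, apply \eqref{eq:scalar} to $u_j$, $v_l$, and
$\eta=\omega_{jl}/m_{jl}$. Multiply by $m_{jl}$, sum, and normalize the
trace. The result is
\begin{multline*}
 \Rea\bigl[\zeta\,\tau\bigl((Y_1-Y_2)(J(Y_1)-J(Y_2))^*\bigr)\bigr]\\
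 \ge\frac{\dot s}{s^2}\Bigl(\bigl\||Y_1|^{s/2}-|Y_2|^{s/2}\bigr\|_2^2
 +\bigl\||Y_1^*|^{s/2}-|Y_2^*|^{s/2}\bigr\|_2^2\Bigr).
\end{multline*}
Take $Y_1=Y$ and $Y_2=\sigma_jY$, and sum over $j$. With $R_1=|Y|^{s/2}$ and
$R_2=|Y^*|^{s/2}$, formulas \eqref{eq:dirichlet} and \eqref{eq:lsi} give
\[
 \Rea\bigl[\zeta\,\tau((LY)J(Y)^*)\bigr]
 \ge\frac{\dot s}{s^2}\sum_{i=1}^2\tau\bigl((LR_i)R_i\bigr)
 \ge\frac{\dot s}{s^2}\Ent(|Y|^s),
\]
because $|Y|$ and $|Y^*|$ have the same eigenvalues. Thus the right side of
\eqref{eq:deriv} is nonpositive.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:spin}]
Let $2\le p<q$ and $z\in\Om_{p,q}$. The case $z=0$ is trivial, so assume
$z\ne0$. If $p=2$, then $|z|\le(q-1)^{-1/2}$, and \eqref{eq:biane} suffices
because $T_{z/|z|}$ is unitary on $L^2$.

Let $p>2$. Join the two quadratic forms by a segment:
\[
 B_t(w)=(1-t)D_p(w)+tD_q(zw)=\alpha_t|w|^2+\Rea(\beta_tw^2),
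 \qquad 0\le t\le1.
\]
These forms are positive definite, and by \eqref{eq:local} they are
nonincreasing in $t$. Define $s(t)\ge2$ by $1-2/s(t)=|\beta_t|/\alpha_t$.
Then $s(0)=p$ and $s(1)=q$. The sublevel sets of $s$ are intervals, since
$|\beta_t|-c\alpha_t$ is convex in $t$ for each real $c$.

Let $t_0$ be the last time at which $s(t)=p$. Then $s\ge p$ on $[t_0,1]$.
If $t_0\le t_1\le t_2\le1$, the set $\{s\le s(t_2)\}$ contains $0$ and $t_2$,
and therefore $t_1$. So $s$ is nondecreasing on $[t_0,1]$. On this interval
$\beta_t\ne0$. Hence $s$ is smooth there, and there is a smooth nonvanishing
$\mu$ with
\[
 \mu(t)^2=\frac{2\beta_t}{s(t)-2},\qquad \mu(1)=z.
\]
It satisfies $B_t(w)=D_{s(t)}(\mu(t)w)$. Since $B_{t_0}\le B_0$, we have
$\mu(t_0)\in\Om_{p,p}$. Lemma~\ref{lem:flow} and \eqref{eq:spindiag} now give
\[
 \|T_zX\|_q\le\|T_{\mu(t_0)}X\|_p\le\|X\|_p.\qedhere
\]
\end{proof}

\end{document}
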